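\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\A}{{\mathbf A}}
\newcommand{\Sp}{{\rm Sp}}\newcommand{\Mp}{{\rm Mp}}\newcommand{\GL}{{\rm GL}}
\newcommand{\Sym}{{\rm Sym}}\newcommand{\FJ}{{\rm FJ}}\newcommand{\Eis}{{\rm Eis}}
\newcommand{\g}{\mathfrak g}\newcommand{\bb}{\mathfrak b}
\newcommand{\ee}{\mathsf e}\newcommand{\hh}{\mathsf h}\newcommand{\ff}{\mathsf f}
\newcommand{\hf}{\tfrac12}\newcommand{\cD}{\mathcal D}\newcommand{\cC}{\mathcal C}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\step}[1]{\smallskip\noindent{\it Step #1.}}

\begin{document}

\title{Fourier--Jacobi periods on $\Sp_{2n}\times\Mp_{2n}$ and central $L$-values}
\author{Claude}
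\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the refined Gan--Gross--Prasad conjecture for $\Sp_{2n}\times\Mp_{2n}$, as formulated by Xue, for every $n$ and every number field. It is an exact formula for the Fourier--Jacobi period of two tempered cusp forms in terms of a central Rankin--Selberg $L$-value. We evaluate an iterated Fourier--Jacobi coefficient of a residual Eisenstein series in two ways. The local factors are matched by a functional equation and the Plancherel formula.
\end{abstract}

\maketitle

\section*{Introduction}

Method C of Gelbart and Piatetski-Shapiro \cite{GePS} integrates a cusp form on $\Sp_{2n}$ against a theta series and a metaplectic Eisenstein series. The integral unfolds to an Euler product, and Ishii and Stade \cite{IS} have shown that its real spherical factors have the same shape as the unramified ones. If the Eisenstein series is replaced by a cusp form, there is nothing to unfold. Gan, Gross and Prasad \cite{GGP} conjectured that the resulting period is still governed by a central $L$-value, and Xue \cite{Xu} predicted an exact formula of Ichino--Ikeda type. In this paper we prove that formula.

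Let $F$ be a number field and $\psi$ a nontrivial character of $F\backslash\A$. Let $W$ be a symplectic space of dimension $2n$, put $G=\Sp(W)$, and let $\omega$ be the Weil representation attached to $\psi$, with theta series $\theta_\Phi$. Let $\pi$ and $\sigma$ be irreducible cuspidal representations of $G(\A)$ and $\Mp(W)(\A)$, with $\sigma$ genuine, both tempered at every place. By \cite{Ar} and \cite{GI} they lift, relative to $\psi$, to isobaric sums
\[
 \Pi=\Pi_1\boxplus\dots\boxplus\Pi_{r_\Pi}\ \text{ on }\GL_{2n+1},\qquad
 \Sigma=\Sigma_1\boxplus\dots\boxplus\Sigma_{r_\Sigma}\ \text{ on }\GL_{2n}
\]
of distinct cuspidal representations, orthogonal and symplectic respectively. For $\varphi\in\pi$, $\Phi\in\omega$ and $\xi\in\sigma$ put
\begin{align*}
 \mathcal P(\varphi,\Phi,\xi)&=\int_{G(F)\backslash G(\A)}\varphi(g)\theta_\Phi(g)\overline{\xi(g)}\,dg,\\
 \alpha_S(\varphi,\Phi,\xi)&=\int_{G(F_S)}\la\pi(g)\varphi,\varphi\ra\la\omega(g)\Phi,\Phi\ra\overline{\la\sigma(g)\xi,\xi\ra}\,dg.
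\end{align*}
Here $S$ is a finite set of places, containing the archimedean and dyadic ones, outside which all data are unramified. The period and the Petersson products use the Tamagawa measure, and $\omega$ carries its $L^2$ product. The measure on $G(F_S)$ comes from the Chevalley volume form and the self-dual measures.

\begin{thm}\label{thm:main}
For every $n\ge1$ we have
\[
 |\mathcal P(\varphi,\Phi,\xi)|^2=2^{1-r_\Pi-r_\Sigma}\,
 \frac{L^S(\hf,\Pi\times\Sigma)}{L^S(1,\Pi,\wedge^2)\,L^S(1,\Sigma,\Sym^2)}\;\alpha_S(\varphi,\Phi,\xi).
\]
\end{thm}

Xue \cite[\S\S3--4]{Xu} showed that $\alpha_S$ converges and is nonnegative, and he computed its unramified factors. By that computation the right side is independent of $S$, and the theorem is his conjectural identity in equal rank. Unequal ranks are not treated here.

The identity was known for $n=1$, and Xue deduced further cases from the Ichino--Ikeda conjecture; see \cite{Qi}, \cite{Xu}. For general $n$, Ginzburg, Jiang and Rallis \cite{GJR} and Yamana \cite{Ya} proved that $\mathcal P\ne0$ forces $L(\hf,\Pi\times\Sigma)\neq0$; see \cite{Ha} for unequal ranks. The unitary analogue of the theorem was obtained by a relative trace formula in \cite{BLX}. For the analogous problem on Whittaker coefficients, see \cite{LM}, \cite{Wh}.

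Our proof starts from a residual representation $T$ of $\Mp_{10n+2}(\A)$ built from $\Sigma$, $\Pi$ and $\sigma$. Two Fourier--Jacobi coefficients take it through the Arthur parameters
\[
 \Sigma[3]\boxplus\Pi[2]\ \longrightarrow\ \Sigma[2]\boxplus\Pi\ \longrightarrow\ \Sigma,
\]
where $[m]$ has dimension $m$. We first show that the composite is an explicit Euler product (Proposition \ref{prop:second}). On the other hand, each arrow is controlled by a Rankin--Selberg integral, and these contribute $\overline{\mathcal P}$ and $\mathcal P$. We compare the two expressions asymptotically along a torus. What remains is one local identity (Proposition \ref{prop:local}), in which $\alpha_S$ appears through the Plancherel formula.

Several ideas are borrowed. Descent is due to Ginzburg, Rallis and Soudry \cite{GRS2}. The composite of two descents starting from $\Sigma[3]$ was studied by Ginzburg, Jiang and Soudry \cite{GJS}. The link between descent, a local identity and formal degrees was found for Whittaker coefficients in \cite{LM}, \cite{ILM}. Our limit of Plancherel measures is modelled on Beuzart-Plessis \cite{BP1}. The main external inputs are the explicit Plancherel measure \cite{BP2}, \cite{HII} and the classification \cite{Ar}, \cite{GI}. The remaining hypotheses of the classification are supplied by the preprints \cite{AG}, \cite{HD}.

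Section \ref{sec:F} contains general lemmas on Fourier coefficients. Section \ref{sec:Z} treats the zeta integrals and proves the local identity. Section \ref{sec:T} computes the two descents of $T$, and Section \ref{sec:P} proves Theorem \ref{thm:main}.

\section{Formulas for Fourier coefficients}\label{sec:F}

\subsection{Notation}
Automorphic forms are smooth, and archimedean representations are smooth Fr\'echet representations of moderate growth. We enlarge $S$ so that the finitely many rational choices made below are integral and nondegenerate outside $S$. In formulas involving $S$, vectors are spherical outside $S$. We write $[H]=H(F)\backslash H(\A)$ and use Tamagawa measures on unipotent groups.

Let $V$ be a symplectic space and $\g=\mathfrak{sp}(V)=\Sym^2V$. For $X\subset V$ isotropic, $P(X)$ is its stabilizer and $N(X)$ the unipotent radical. The symbol $\rtimes$ denotes normalized induction, including the Weil character of $\psi$ on covers. For a nilpotent subalgebra $\bb$ and $Y\in\g$ orthogonal to $[\bb,\bb]$, put
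\[
 \phi_{\bb,Y}(g)=\int_{[\exp\bb]}\phi(ug)\,\psi(-\operatorname{tr}(Y\log u))\,du .
\]

Suppose $V=V_1\oplus V'$, where $V_1=V_1^+\oplus V_1^-$ has a symplectic basis $e_{\pm1},\dots,e_{\pm d}$. Let $U$ be the unipotent radical of the stabilizer of the flag $\la e_1\ra\subset\la e_1,e_2\ra\subset\dots\subset V_1^+$. It maps onto the Heisenberg group of $V'$; let $U'$ be the preimage of the center. The Weil representation $\omega_{V'}$ extends to $U\rtimes\Mp(V')$. The group $U'$ acts by a character $\psi_U$ which is nontrivial on the root groups of $e_i-e_{i+1}$ and $2e_d$. For $\Phi$ in $\omega_{V'}$ or $\overline\omega_{V'}$, set
\[
 \FJ_d(\phi,\Phi)(g)=\int_{[U]}\phi(ug)\theta_\Phi(ug)\,du .
\]

\subsection{Exchange of roots}

\begin{lem}[{\cite[\S7.1]{GRS2}}]\label{lem:ex}
Let $\mathfrak c\oplus\mathfrak x\oplus\mathfrak y$ be a nilpotent subalgebra, and suppose that $\chi=\operatorname{tr}(Y\,\cdot)$ vanishes on $\mathfrak x+\mathfrak y$. Assume that $\mathfrak c\cap\ker\chi$ is an ideal, and that the quotient is a Heisenberg algebra polarized by $\mathfrak x$ and $\mathfrak y$. Then
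\[
 \phi_{\mathfrak c+\mathfrak x,Y}(g)=\int_{\mathfrak x(\A)}\phi_{\mathfrak c+\mathfrak y,Y}(e^xg)\,dx .
\]
\end{lem}

This is Fourier inversion. Equivariance under $\mathfrak y$ makes the integrand rapidly decreasing in $x$, and supported on integral points outside $S$. For the same reason, the integral converts any nonzero continuous $(\mathfrak c+\mathfrak y,\chi)$-equivariant local functional into a nonzero $(\mathfrak c+\mathfrak x,\chi)$-equivariant one. Repeated integrals of this kind are taken in the order in which they arise.

\begin{lem}\label{lem:van}
Let $\phi$ belong to a representation whose component at some finite place is a subquotient of a representation induced from a character of a parabolic subgroup. Let $\mathcal Z$ be the union of the conjugates of its nilradical. If $\phi_{\bb,Y}\ne0$, then $Y+\bb^\perp$ meets $\mathcal Z$.
\end{lem}
\begin{proof}
Twisted Jacquet functors are exact, so some orbit of $\exp\bb$ on the flag variety supports an equivariant functional. Hence $Y$ is orthogonal to $\bb\cap\mathfrak p$ for a conjugate $\mathfrak p$ of the parabolic subalgebra. This says that $Y\in\bb^\perp+\mathfrak p^\perp$.
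\end{proof}

The next lemma uses the deformation method of Gomez, Gourevitch and Sahi \cite{GGS}. Let $(\ee,\hh,\ff)$ be an $\mathfrak{sl}_2$-triple with centralizer $\mathfrak z$. Let $Z\in\mathfrak z$ be semisimple with integer eigenvalues, and let $\mathfrak n$ be the $Z$-positive part of $\mathfrak z$. Put $\bb_t=\mathfrak n+\g^{\hh+tZ}_{>1}$, where the superscript indicates the grading. Write $\bb_0$ and $\bb_\infty$ for its values at small and large $t>0$.

\begin{lem}\label{lem:def}
In Lemma \ref{lem:van}, assume that $\mathcal Z\cap(\ff+\g^\ee)\subset\ff+\mathfrak z$, where $\g^\ee$ is the centralizer of $\ee$. Then
$\phi_{\bb_0,\ff}(g)=\int\phi_{\bb_\infty,\ff}(yg)\,dy$,
the integral being over the $Z$-negative part of $\exp\bb_0(\A)$.
\end{lem}
\begin{proof}
Fix $t>0$ and grade $\g$ by $\hh+tZ$. Let $\g_1^\pm$ be the $Z$-positive and $Z$-negative parts of $\g_1$, so that $\bb_{t\pm\epsilon}=\bb_t+\g_1^\pm$. By $\mathfrak{sl}_2$-theory, $\operatorname{tr}(\ff[\,\cdot,\cdot\,])$ pairs $\g_1^-$ perfectly with $\g_1^+/\mathfrak k$, where $\mathfrak k=\g_1^+\cap\g^\ff$.

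Expand $\phi_{\bb_{t-\epsilon},\ff}$ along $\mathfrak k/(\mathfrak k\cap\mathfrak n)$. If a nonconstant term were nonzero, Lemma \ref{lem:van} would give an element of $\mathcal Z\cap(\ff+\g_{\ge-1})$ whose projection to $\g^\ee_{-1}$ is not in $\mathfrak z$. Since $\g=[\ff,\g]\oplus\g^\ee$, conjugation by $\exp\g_{\ge1}$ moves it into $\ff+\g^\ee$ without changing that projection. This contradicts the assumption. So only the constant term survives, and Lemma \ref{lem:ex} expresses it as an integral of $\phi_{\bb_{t+\epsilon},\ff}$ over $\g_1^-$. Now pass through the finitely many jumps.
\end{proof}

\subsection{The integral $\Lambda(f)$}
Call an isotropic subspace $X$ {\it relevant} if $\psi_U$ is trivial on $U'\cap N(X)$.

\begin{lem}\label{lem:orb}
Every relevant subspace is $U$-conjugate to $\la e_{-1},\dots,e_{-j}\ra\oplus X_0$, with $0\le j\le d$ and $X_0\subset V'$.
\end{lem}
\begin{proof}
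By the Bruhat decomposition we may assume that $X$ is spanned by some of the $e_{\pm i}$ and a subspace of $V'$. Put $t_i=\pm1$ if $e_{\pm i}\in X$, and $t_i=0$ otherwise. Relevance gives $t_1\le\dots\le t_d\le0$.
\end{proof}

Now work over a local field, or place by place over $F_S$. Let $X$ be as in Lemma \ref{lem:orb} with $j=d$. Let $I$ be induced from a representation $\mathcal V$ of the Levi quotient of $P(X)$, not necessarily admissible. Let $\lambda$ be a continuous $(U'\cap P(X),\psi_U)$-equivariant map from $\mathcal V$ to a Banach space.

\begin{lem}\label{lem:reg}
There is a $U'$-stable open subset $\Omega$ of the Grassmannian, containing $U'X$ as a closed subset, with the following property. The integral
\[
 \Lambda(f)=\int_{(U'\cap P(X))\backslash U'}\lambda(f(u))\psi_U(u)^{-1}du,
\]
defined for $f$ compactly supported in $\Omega$, extends uniquely to a continuous $(U',\psi_U)$-equivariant map on $I$.
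\end{lem}
\begin{proof}
We may take $X=V_1^-\oplus X_0$. Let $\Omega$ consist of the $X'$ for which $X'+(V_1^+)^\perp=V$ or $X'\cap(V_1^++\la e_{-d}\ra)=0$. The second condition fails on the closure of $U'X$. The first defines an affine bundle over the Grassmannian of $V'$, in which unipotent orbits are closed. Thus $U'X$ is closed in $\Omega$. By Lemma \ref{lem:orb}, $\Omega$ contains all relevant points.

Let $I_\Omega$ be the space of Schwartz sections on $\Omega$. It suffices to show that $I/I_\Omega$ has no $(U',\psi_U)$-homology. For then $I$ and $I_\Omega$ have the same coinvariants, and continuity follows from the open mapping theorem. Over a $p$-adic field the vanishing holds because no point outside $\Omega$ is relevant.

Over an archimedean field we argue as in \cite{CHM}. Stratify the complement of $\Omega$ by $U'$-stable Nash manifolds on which $\mathfrak u'\cap\mathfrak n(X')$ has constant dimension. On each stratum choose a Nash section $\zeta$ of this bundle with $d\psi_U(\zeta)=2\pi i$. By Borel's lemma, $I/I_\Omega$ is built from spaces of Schwartz sections of $\Sym^m(\text{conormal})\otimes\mathcal V$ on the strata, by extensions and surjective inverse limits. On the Koszul complex of such a space, wedging with $\zeta$ is a homotopy from $0$ to the Lie derivative along $\zeta$. The section $\zeta$ fixes the base, kills $\mathcal V$, and acts nilpotently on the other factors. So this derivative is $-2\pi i$ plus a nilpotent operator, and the complex is acyclic.
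\end{proof}

We shall integrate $\lambda(f(u))$ over $(U\cap P(X))\backslash U$ against functions that transform by $\psi_U^{-1}$ and are Schwartz in the remaining Heisenberg variables. In such integrals $\Lambda$ is applied first.

\section{Zeta integrals on $\Sp_{2n}\times\GL_d$ and $\Mp_{2n}\times\GL_d$}\label{sec:Z}

In this section $V'=W$ and $N=N(V_1^+)$, and induction is from $P(V_1^-)$. A superscript ${\rm Wh}$ means that the Whittaker functional has been applied on the general linear factors. Local equal-rank Fourier--Jacobi functionals are unique up to a scalar \cite{Su}, \cite{SZ}; we refer to this as {\it uniqueness}.

\subsection{The integral $J(t)$}
Let $(\varrho,\varrho',\mathbf r)$ be $(\sigma,\pi,\Sym^2)$ with $\Phi\in\overline\omega$, or $(\pi,\sigma,\wedge^2)$ with $\Phi\in\omega$. Put $p(v\otimes\Phi,v')=\int_{[G]}v\,\theta_\Phi\overline{v'}$. Let $\tau$ be a unitary cuspidal representation of $\GL_d(\A)$, or $\Pi$, or $\Sigma$. Define
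\begin{align*}
 C^S(t)&=\frac{L^S(t,\varrho\times\tau)L^S(2t,\tau,\mathbf r)}{L^S(t+1,\varrho\times\tau)L^S(2t+1,\tau,\mathbf r)},\\
 D^S(t)&=\frac{L^S(t+\frac12,\varrho'\times\tau)}{L^S(t+1,\varrho\times\tau)L^S(2t+1,\tau,\mathbf r)}.
\end{align*}
The global intertwining operator on $\tau|\cdot|^t\rtimes\varrho$ is $C^S(t)M$, where $M$ is the standard operator over $F_S$. We form $M$ with an element of $\Sp(V_1)(F)$ preserving the Whittaker character of $\GL_d$.

\begin{prop}[cf.\ \cite{GJRS}]\label{prop:RS}
For $f\in\tau|\cdot|^t\rtimes\varrho$, $v'\in\varrho'$ and $\re t$ large,
\[
 \int_{[G]}\FJ_d(\Eis(f),\Phi)\overline{v'}=D^S(t)J(t;f),\qquad
 J(t;f)=\int_{N(F_S)}p(f^{\rm Wh}(u)\otimes u\Phi,v')\,du .
\]
In the first case, $\pi$ may be any cuspidal representation with generic parameter.
\end{prop}
\begin{proof}
Unfold the Eisenstein series. Only the orbits of Lemma \ref{lem:orb} contribute. If $j<d$, then $X_0\ne0$. In this case $N(X)$ contains both the subgroup $X_0$ of the Heisenberg group and $G\cap N(X_0)$. Integrating $\theta_\Phi$ over the first gives a function invariant under the second, so the term vanishes by cuspidality. The orbit $j=d$ gives $J$, with $\A$ in place of $F_S$.

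At a place outside $S$, write $\varrho=\tau'\rtimes1$ with $\tau'$ on $\GL_n$. For parameters in general position, uniqueness identifies the local functional with the integral of Method C for $\varrho'\times\tau'$. In a cone of convergence, Fubini's theorem then identifies $J$ with the integral of \cite{GRS1}, \cite{Ka} for $\varrho'$ and $\tau|\cdot|^t\times\tau'$, with the Whittaker function given by Jacquet's integral. For a normalized unramified Whittaker function of $\tau''$, these integrals equal $L(\hf,\varrho'\times\tau'')$ divided by $L(1,\tau'',\Sym^2)$ in the first case, and by $L(1,\tau'')L(1,\tau'',\wedge^2)$ in the second. Jacquet's integral supplies $L(t+1,\tau\times\tau'^\vee)^{-1}$. The quotient of the two evaluations is the Euler factor of $D^S$.

The normalized functional is rational in the parameters. It is regular when $\sigma$ is tempered and $\pi$ has exponents less than $\frac12$, since there $\alpha$ converges and is nonzero on spherical vectors \cite[\S4]{Xu}. So the formula holds in all cases.
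\end{proof}

Take $\tau=\Pi$ in the first case and $\tau=\Sigma$ in the second. We write ${\rm Res}$ for $\lim_{t\to1/2}(t-\hf)^{r_\tau}$, and put $C_\tau={\rm Res}\,C^S$ and $D_\tau={\rm Res}\,D^S$. Then $D_\tau\ne0$, so $J$ is holomorphic at $\frac12$. Moreover
\begin{equation}\label{eq:CD}
 \frac{C_\Pi}{D_\Pi}=\frac{2^{-r_\Pi}L^S(\hf,\Pi\times\Sigma)}{L^S(1,\Pi,\wedge^2)},\qquad
 \frac{C_\Sigma}{D_\Sigma}=\frac{2^{-r_\Sigma}L^S(\hf,\Pi\times\Sigma)}{L^S(1,\Sigma,\Sym^2)}.
\end{equation}

Below, $a\to0$ means that $a\in F_S^\times$ runs through the powers of an element whose components are uniformizers or lie in $(0,1)$.

\begin{lem}\label{lem:asy}
In the second case, let $a$ act on $V_1^+$ as a scalar, and let $\delta$ be the modulus character of $P(V_1^+)$. For $K$-finite $f$,
\[
 \lim_{a\to0}\delta(a)^{-1/2}|\det a|^{1/2}J(\hf;af)=p\Bigl(\int_{N(F_S)}f^{\rm Wh}(u)\,du\otimes\Phi,\ v'\Bigr).
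\]
\end{lem}
\begin{proof}
By uniqueness, $J$ is a product of local integrals. Each is meromorphic in $t$ and holomorphic at $\frac12$, as one sees by taking sections of small support at the other places. So we work at one place.

For $\re t$ large, substitute $u\to aua^{-1}$. Dominated convergence gives the formula, with $|\det a|^t$ in place of $|\det a|^{1/2}$.

The element $a$ contracts $N$, and $N\subset U$. Hence replacing $f$ by $Yf$ with $Y\in\operatorname{Lie}N$ gains a power of $a$. In the $p$-adic case, replacing $f$ by $(u-1)f$ gives zero for small $a$. On the Jacquet module, $a$ satisfies a polynomial with roots of the form $\delta^{1/2}|a|^{c+mt}$, where $|m|\le d$. As in \cite[\S\S12.4, 15.2]{Wal}, these two facts give an asymptotic expansion of $J(t;af)$ in terms $\delta^{1/2}|a|^{c+mt}\log^l|a|$. It has meromorphic coefficients and is locally uniform in $t$ off a discrete set.

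Its leading coefficients factor through the Jacquet module. For imaginary $t$ the induced representation is tempered, so every term that occurs has $\re c\ge0$. For $\re t>0$, therefore, only terms with $m=-d$ and $\re c=0$ affect the limit. We have identified these for $\re t$ large. The formula thus holds uniformly on a small circle around $\frac12$, and at $\frac12$ by the maximum principle.
\end{proof}

\subsection{The integral $A_t$}
For the rest of this section we work over $F_S$, with $d=2n+1$ and $\tau$ any irreducible tempered representation. For $f\in\tau|\cdot|^t\rtimes\sigma$ and a $K$-finite vector $\eta=\xi\otimes\Phi_1$ of $\sigma\otimes\overline\omega$, put
\[
 A_t(f,\Phi;\eta)=\int_{N(F_S)}\la f^{\rm Wh}(u)\otimes u\Phi,\eta\ra\,du,\qquad m_t(g)=A_t(f,\Phi;g^{-1}\eta).
\]
Apply Lemma \ref{lem:reg} to a space $\mathcal V$ of holomorphic families that decrease rapidly in a vertical strip. It shows that $A_t$ is entire, that $e^{t^2}A_t$ is equicontinuous in strips, and that $A_t$ depends continuously on $\tau$. Let $\Xi$ be Harish-Chandra's function on $G(F_S)$.

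\begin{lem}\label{lem:est}
There are $\epsilon,\nu>0$ such that $m_t$ and its derivatives are $O(\Xi(g)\|g\|^{-\nu})$ for $\re t>-\epsilon$, locally uniformly in $t$ and $\tau$.
\end{lem}
\begin{proof}
The Schr\"odinger model gives $\la gu\Phi,\Phi_1\ra\ll\|g\|^{-2\nu}$ for some $\nu>0$, uniformly in $u$. For $\re t>0$, the function $\la gf^{\rm Wh}(u),\xi\ra$ is majorized by a finite sum of the same expressions for spherical vectors in principal series, with parameter $0$ on $G$ and parameters close to $\re t$ on $\GL_d$. By the Gindikin--Karpelevich formula these integrate to multiples of $\Xi(g)$. So $m_t\ll\Xi(g)\|g\|^{-2\nu}$ for $\re t>0$.

On $\re t=-1$, continuity gives $e^{t^2}m_t\ll\|g\|^c$ for some $c$. Apply the three lines theorem between $\re t=-1$ and $\re t=\epsilon$, with $\epsilon$ small. Derivatives of $m_t$ are functions of the same kind.
\end{proof}

For tempered $\pi'$, with $v$ running over an orthonormal basis, put
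\begin{align*}
 \beta_{\pi'}(\eta',\eta)&=\sum_v\int_{G(F_S)}\la g\eta',\eta\ra\overline{\la gv,v\ra}\,dg,\\
 Z_{\pi'}(t;f,\Phi)&=\sum_v\int_{G(F_S)}m_t(g)\overline{\la gv,v\ra}\,dg .
\end{align*}
Using dual bases, both extend holomorphically to inducing parameters near the tempered axis. For $\re t>0$,
\begin{equation}\label{eq:Z}
 Z_{\pi'}(t;f,\Phi)=\int_{N(F_S)}\beta_{\pi'}(f^{\rm Wh}(u)\otimes u\Phi,\eta)\,du .
\end{equation}
If $\beta_{\pi'}\ne0$, sections of small support make this nonzero. The Plancherel formula gives
\begin{equation}\label{eq:Pl}
 A_t(f,\Phi;\eta)=\int Z_{\pi'}(t;f,\Phi)\,d\mu(\pi')\qquad(\re t>-\epsilon).
\end{equation}

\subsection{The functional equation}
We say that $\pi'$ is {\it in general position} if it is induced from a discrete series with trivial stabilizer in the Weyl group. With Artin factors over $F_S$, put
\[
 \Gamma(t,\pi',\tau)=\frac{\gamma(t+\frac12,\pi'\times\tau)}{\gamma(t,\sigma\times\tau)\,\gamma(2t,\tau,\Sym^2)}.
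\]

\begin{prop}\label{prop:FE}
Let $\pi'$ be in general position, with $\beta_{\pi'}\ne0$. There is a constant $\kappa(\pi',\tau)$ such that
\[
 Z_{\pi'}(-t;Mf,\Phi)=\kappa(\pi',\tau)\,\Gamma(t,\pi',\tau)\,Z_{\pi'}(t;f,\Phi)\qquad(|\re t|<\epsilon).
\]
Its absolute value is a continuous function of $\tau$ alone, equal to $1$ at $\tau=\Pi_S$.
\end{prop}
\begin{proof}
{\it Step 1.} We approximate $\pi'$ by cusp forms, following Burger and Sarnak \cite{BS}. Choose distinct places $u,u',q\notin S$ and put $S'=S\cup\{u,u'\}$. Let $\pi'_u$ be a supercuspidal summand of $\sigma_u\otimes\overline\omega_u$. One exists by the local Gan--Gross--Prasad theorem \cite{At}, applied to a packet of supercuspidals. Let $\pi'_{u'}$ be unramified and in general position. Since $\beta$ is continuous and nonzero, the Plancherel formula puts $\pi'_{S'}$ in the support of $\sigma_{S'}\otimes\overline\omega_{S'}$.

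Consider the functions $\sigma(g)\xi\cdot\theta_\Phi$ on $[G]$, with $\Phi\in\overline\omega$ and $g\to\infty$ in $\Mp(W)(F_q)$. Theta series are square-integrable. By the Howe--Moore theorem, the $G(F_{S'})$-matrix coefficients of these functions tend to the products of those of $\xi$ and of $\theta_\Phi$. Hence $\pi'_{S'}$ is a limit of $S'$-components of automorphic representations $\pi^{(j)}$ that pair nontrivially with such functions. They are cuspidal because of $u$, and unramified outside $S\cup\{u,q\}$.

Convergence at $u'$ forces their Arthur parameters to be generic. Their exponents are therefore bounded away from $\frac12$ \cite{LRS}, and standard modules with such parameters are irreducible. As in \cite[Appendix A]{ILM}, the inducing data of a subsequence converge to those of $\pi'_{S'}$. Likewise, congruence subgroups of growing level at $q$ give cuspidal representations $\tau^{(j)}$ of $\GL_d(\A)$, unramified outside $S\cup\{u,q\}$, which tend to $\tau$ at $S$ and to a fixed supercuspidal at $u$.

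\step2 Apply Proposition \ref{prop:RS} for $\pi^{(j)}$ and $\tau^{(j)}$ to both sides of the functional equation of the Eisenstein series. Then use the functional equations of the partial $L$-functions. (Shahidi's factors agree with Artin's up to roots of unity \cite{He}.) By uniqueness, we obtain the asserted identity over $S\cup\{u\}$, with $\kappa$ replaced by a function of $t$ that comes from the place $q$. This function has period $2\pi i/\log Nq$.

Let $j\to\infty$, using Lemma \ref{lem:est}. The identity holds for $\pi'$ and $\tau$ with a factor $\kappa_S(t)\kappa_u(t)$ of the same period. Since $q$ is arbitrary, this product is constant. So $\kappa_S$ has period $2\pi i/\log Nu$. Since $u$ is arbitrary, $\kappa_S$ is constant.

\step3 Choose a similitude of $V$ with multiplier $-1$ which preserves $W$, is diagonal on $V_1$, and inverts $\psi_U$. It carries $\pi'$, $\sigma$ and $\omega$ to their complex conjugates \cite{LST}. Conjugating the functional equation gives $|\kappa(\pi',\tau^\vee)|=|\kappa(\pi',\tau)|$.

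Now apply the equation twice; the factors involving $\pi'$ cancel. We find that $|\kappa|^2$ is the absolute value of the scalar $M(-t)M(t)$ multiplied by
\[
 \gamma(t,\sigma\times\tau)\,\gamma(-t,\sigma\times\tau^\vee)\,\gamma(2t,\tau,\Sym^2)\,\gamma(-2t,\tau^\vee,\Sym^2).
\]
This is continuous in $\tau$. It equals $1$ for $\tau=\Pi_S$, because the two global intertwining operators are inverse to each other.
\end{proof}

\subsection{Computation of $A_{-1/2}$}

\begin{prop}\label{prop:local}
There are constants $\kappa_{\pi'}$ of absolute value $1$ such that, for $f\in\Pi_S|\cdot|^{1/2}\rtimes\sigma_S$,
\[
 A_{-1/2}(Mf,\Phi;\eta)=2^{|S|}\sum_{\pi'}\kappa_{\pi'}Z_{\pi'}(\hf;f,\Phi).
\]
The sum is over the $L$-packet of $\Pi_S$.
\end{prop}
\begin{proof}
We use the following form of the Plancherel measure (\cite{BP2} at finite places, \cite{HII} at infinite ones). Let $\pi_0$ be a discrete series whose parameter has $r$ summands. On the family $\pi'=\delta_1|\cdot|^{iy_1}\times\dots\times\delta_l|\cdot|^{iy_l}\rtimes\pi_0$, near a point in general position,
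\[
 d\mu=2^{1-r}\,|\gamma^*(0,\pi',\wedge^2)|\prod_i\frac{dy_i}{2\pi},
\]
where $\gamma^*$ is the leading Taylor coefficient.

At each $v\in S$, write the parameter of $\Pi_v$ as $\bigoplus_{i\le l}(\delta_i\oplus\delta_i^\vee)\oplus\bigoplus_{j\le r}\vartheta_j$, with the $\vartheta_j$ distinct and orthogonal. Twist the $\delta_i$ slightly, so that all summands become distinct, and call the result $\tau$. By \eqref{eq:Pl} and Proposition \ref{prop:FE},
\[
 A_{-t}(Mf,\Phi;\eta)=\int\kappa(\pi',\tau)Z_{\pi'}(t;f,\Phi)\,\Gamma(t,\pi',\tau)\,d\mu(\pi')
\]
for small $t>0$. Here $\kappa$ is bounded, $Z_{\pi'}$ decreases rapidly in $\pi'$, and $\Gamma$ grows polynomially. Both sides are thus holomorphic for $0<\re t<\frac12$, and the identity holds there.

Put $t=\frac12-\epsilon$ and let $\epsilon\to0^+$. Up to a factor of absolute value tending to $1$, the $v$-component of $\Gamma$ is
$\gamma(2\epsilon,\tau,\Sym^2)/\gamma(\epsilon,\pi'\times\tau)$.
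On the imaginary axis, $\gamma(s,\cdot)$ has one simple zero for each summand $|\cdot|^{iy}$ of the parameter, and no other zeros or poles. Near a member of the packet of $\tau_v$, the measure $\Gamma\,d\mu$ is therefore asymptotic, up to a constant phase, to
\[
 2^{r}\cdot2^{1-r}\prod_{i=1}^l\frac{2\epsilon}{\epsilon^2+y_i^2}\,\frac{dy_i}{2\pi}.
\]
This tends to twice the point mass.

Near any other parameter $\phi'$, the density is bounded by a constant times a product with one factor for each $\delta_i$ and each $\vartheta_j$. If $\delta_i$ occurs $m$ times in $\phi'$, or $\vartheta_j$ occurs $2m$ times, the factor is respectively
\[
 \epsilon\,\frac{\prod_{p<q}(y_p-y_q)^2}{\prod_{p\le m}(\epsilon^2+y_p^2)}\qquad\text{or}\qquad
 \epsilon\,\frac{\prod_{p<q}(y_p^2-y_q^2)^2}{\prod_{p\le m}(\epsilon^2+y_p^2)}.
\]
If $\vartheta_j$ occurs $2m+1$ times, it is at most $\prod_py_p^2/(\epsilon^2+y_p^2)$. Singling out the smallest $|y_p|$ bounds the displayed factors by $O(\sum_p\epsilon/(\epsilon^2+y_p^2))$ when $m\ge1$. So every factor has bounded integral. Since $\phi'\ne\tau_v$ has the same dimension as $\tau_v$, some summand is missing from $\phi'$, and its factor is $\epsilon$. The constants grow polynomially in $\phi'$, so these regions contribute nothing in the limit.

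This proves the formula for $\tau$, with constants of absolute value $|\kappa(\pi',\tau)|$. Finally let $\tau\to\Pi_S$ along a sequence on which the constants converge. The representations $\delta_1\times\dots\times\delta_l\rtimes\pi_0$ then decompose into the members of the packet of $\Pi_S$, each occurring once.
\end{proof}

\section{Fourier--Jacobi coefficients of a residual representation}\label{sec:T}

In this section we assume that $L(\hf,\Pi\times\Sigma)\ne0$. Put $k=2n$ and
\[
 V=V_1\oplus V',\qquad V'=V_2\oplus W,\qquad X=V_1^-\oplus V_2^+,
\]
where $\dim V_1=2k+2$ and $\dim V_2=2k$. We realize $\overline\omega_{V'}$ on Schwartz functions from $V_2^-$ to $\overline\omega$.

\subsection{The representation $T$}
Form the Eisenstein series of $\Sigma|\cdot|^s\times\Pi|\cdot|^t\rtimes\sigma$ on $\Mp(V)$, starting from cuspidal data. Near $(1,\frac12)$ the rank one intertwining operators are holomorphic, with two kinds of exception. Each $\Sigma_i$ gives a simple pole from $L(s,\Sigma_i\times\Sigma)$. Each $\Pi_j$ gives a simple pole from $L(t,\Pi_j\times\Sigma)L(2t,\Pi_j,\Sym^2)$.

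Multiply by $(s-1)^{r_\Sigma}(t-\frac12)^{r_\Pi}$, and let $T$ be the space of values at $(1,\frac12)$. Only the Weyl elements that invert every block survive in the constant terms. This has three consequences.

\smallskip
(T1) $T$ is square-integrable, hence is the irreducible Langlands quotient. At an unramified place it is a subquotient of
\[
 \chi_1({\det}_3)\times\dots\times\chi_n({\det}_3)\times\mu_1({\det}_2)\times\dots\times\mu_n({\det}_2)\rtimes\omega^{\rm even}_{\Mp_2},
\]
where $\Sigma_v=\bigoplus\chi_i^{\pm1}$ and $\Pi_v=1\oplus\bigoplus\mu_i^{\pm1}$. So Lemma \ref{lem:van} applies, for a flag with $2k+2$ steps whose two middle steps are lines. Every $Y\in\mathcal Z$ therefore satisfies
\begin{equation}\label{eq:small}
 Y^{2k+2}=0,\qquad\operatorname{rank}Y^{2k}\le2 .
\end{equation}

(T2) The constant term of $\phi\in T$ along $P(X)$ is an Eisenstein series on $\GL(X)$ attached to $\Pi|\cdot|^{-1/2}\times\Sigma|\cdot|^{-1}$, with values in $\sigma$.

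\smallskip
(T3) The constant term along any maximal parabolic subgroup is a sum of terms of the following kind. The general linear part has cuspidal support consisting of some $\Sigma_i|\cdot|^{-1}$ and some $\Pi_j|\cdot|^{-1/2}$. The metaplectic part is square-integrable. Its parameter arises from $\Sigma[3]\boxplus\Pi[2]$ on replacing these $\Sigma_i[3]$ by $\Sigma_i$ and deleting these $\Pi_j[2]$. For $P(V_2^+)$, the term involving no $\Pi_j$ is ${\rm Res}\,\Eis(f_\phi)$, for some
$f_\phi\in\Sigma|\cdot|^{-1}\rtimes(\Pi|\cdot|^{1/2}\rtimes\sigma)$.

\smallskip
Let $\lambda(\phi)\in\sigma$ be the Whittaker coefficient of the constant term in (T2), for the flag through $V_2^+$. The character agrees on the two blocks with those of Section \ref{sec:Z}. Its value on the connecting root is fixed in \S\ref{ss:second}. Let $a\in F_S^\times$ act on $V_2^+$ as a scalar, and let $\delta_V$ be the modulus character of $P(V_2^+)\subset\Sp(V)$. We suppress the Weil character of $a$, which will cancel against that of $\overline\omega$.

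\begin{lem}\label{lem:lam}
The maps $\lambda_a(\phi)=\delta_V(a)^{-1/2}|\det a|\,\lambda(a\phi)$ are equicontinuous for $|a_v|\le1$. As $a\to0$ they converge to
\[
 \lambda_0(\phi)=L^S(\hf,\Pi\times\Sigma)^{-1}\,C_\Pi\,(Mf_\phi)^{\rm Wh}(1).
\]
\end{lem}
\begin{proof}
By (T2), $\lambda_a$ is $L^S(\frac32,\Pi\times\Sigma)^{-1}$ times a Jacquet integral over $F_S$, with its character scaled by $a$. This integral converges absolutely, since $\Pi$ and $\Sigma$ are tempered and $-\frac12>-1$. It tends to the intertwining integral that interchanges the two blocks. The global intertwining integral is $L^S(\frac12,\Pi\times\Sigma)/L^S(\frac32,\Pi\times\Sigma)$ times this limit. By (T3) it is also $C_\Pi(Mf_\phi)^{\rm Wh}(1)$.
\end{proof}

\subsection{The first descent}
For $x=\phi\otimes\Phi\in T\otimes\overline\omega_{V'}$, put $\cD(x)=\FJ_{k+1}(\phi,\Phi)$.

\begin{prop}\label{prop:first}
{\rm(i)} Let $X_p\subset V'$ be isotropic, with dual isotropic subspace $X_p^*$. Let $c_p$ denote the constant term along $P(X_p)$. Then
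\[
 c_p\cD(x)(1)=\int_{(V_1^+\otimes X_p^*)(\A)}\FJ_{k+1}\bigl(c_p(y\phi),(y\Phi)(0)\bigr)(1)\,dy,
\]
where $\Phi$ is viewed as a function on $X_p^*$. The terms of {\rm(T3)} involving some $\Pi_j$ contribute zero.

{\rm(ii)} $\cD(x)$ lies in the discrete spectrum of $\Sp(V')$, with parameter $\Sigma[2]\boxplus\Pi$.

{\rm(iii)} The analogue of $\cD$ formed with $\psi(c\,\cdot)$ vanishes if $c\in F^\times$ is not a square.
\end{prop}
\begin{proof}
(i) Apply Lemma \ref{lem:def}, with $\ff$ regular in $\mathfrak{sp}(V_1)$ and $Z$ central in $\mathfrak{gl}(X_p)$. To check the hypothesis, take $Y\in\mathcal Z\cap(\ff+\g^\ee)$ and a highest weight vector $v\in V_1$. The vectors $Y^jv$ with $j\le2k+1$ span $V_1$. By \eqref{eq:small}, $Y$ preserves $V_1$ and is nilpotent there. The only nilpotent element of Kostant's slice is $\ff$, so $Y\in\ff+\mathfrak z$. Unfolding the sum over $X_p^*(F)$ in the theta series gives the formula.

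If some $\Pi_j$ is deleted, choose an unramified place where the central characters of all the $\Pi_j$ are trivial. There the metaplectic part is a subquotient of a representation induced from a character, for a flag with at most $2k$ steps. By Lemma \ref{lem:van}, its coefficient $\FJ_{k+1}$ is zero.

(ii), (iii) By (i), $c_p\cD(x)$ has normalized central exponent $|\det|^{-1/2}$ for every $p$. Suppose all $\cD(x)$ are $O(\prod\alpha^{\nu_\alpha})$ on a Siegel set, the product being over the simple roots. The difference between $\cD(x)$ and its constant term for $\alpha$ decreases rapidly in $\alpha$ \cite[I.2.10]{MW}. So $\nu_\alpha$ may be replaced by the coefficient of $\alpha$ in the half sum of the positive roots minus $(\frac12,\dots,\frac12)$. Doing this for each $\alpha$ shows that $\cD(x)$ is square-integrable.

At an unramified place, filter $\chi(\det_m)\rtimes\varrho$ by the orbits of Lemma \ref{lem:orb}; compare \cite[Chapter 6]{GRS2}. For $d\ge2$, only $j=0$ and $j=1$ contribute to the Jacquet module $\FJ_d$. The first contribution is induced from $\FJ_d(\varrho)$, and the second is $\chi(\det_{m-1})\rtimes\FJ_{d-1}(\varrho)$. There are only $k$ blocks in (T1), so $\FJ_{k+1}(T_v)$ is a subquotient of
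\[
 \chi_1({\det}_2)\times\dots\times\chi_n({\det}_2)\times\mu_1\times\dots\times\mu_n\rtimes\FJ_1(\omega^{\rm even}_{\Mp_2}).
\]
Thus $\cD(x)$ is a square-integrable Hecke eigenfunction with the stated parameter, which gives (ii). At a place where $c$ is not a square, the last factor vanishes for $\psi(c\,\cdot)$. This gives (iii).
\end{proof}

\subsection{The second descent}\label{ss:second}
Fix $\xi\in\sigma$ and $\Phi'\in\omega$. For a form $\phi'$ on $\Sp(V')$, put
\[
 B(\phi')=\int_{[G]}\FJ_k(\phi',\Phi')\,\overline\xi .
\]
Write $(\cdot,\cdot)$ for the bilinear $L^2$ pairing of $\overline\omega$ with $\omega$.

\begin{prop}\label{prop:second}
There is $y_0\in V_2^-(F)$ such that
\[
 B(\cD(x))=2^{1-|S|}\int_{((U\cap P(X))\backslash U)(F_S)}\la\lambda(u\phi),\xi\ra\,\bigl((u\Phi)(y_0),\Phi'\bigr)\,du .
\]
\end{prop}
\begin{proof}
Let $R$ be the irreducible representation of dimension $2k+1$ of a triple $(\ee,\hh,\ff)$, with its invariant quadratic form. Let $E=E_+\oplus E_-$ be a symplectic plane with standard triple $(\ee',Z,\ff')$. For $c\in F^\times$, the element $\ff_c=\ff+c\ff'$ has neutral element $\hh+Z$. Under it, $E\otimes R$ is an orthogonal sum of irreducible modules of dimensions $2k+2$ and $2k$.

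On the plane of weight one, the form $\la\ff_cv,v\ra$ has the isotropic line $\ell=E_-\otimes R_2$. So it represents opposite square classes on the two summands. On the larger summand the class is a fixed multiple of $c$. Scaling $\ff'$, we may identify the summands for $c=1$ with $V_1$ and $V_2$, in such a way that $\ff_1$ gives the characters of our two descents. Other values of $c$ correspond to $\psi(c\,\cdot)$.

The graded Lagrangian $E_-\otimes R$ has a positive part which is a graph over $V_2^+$. It therefore equals $u_0X$, for a rational element $u_0\in\exp(V_1^+\otimes V_2^-)$ of weight zero. Let $y_0$ be the Heisenberg coordinate of $u_0$. We take the character defining $\lambda$ to be the transport of $\ff$ by $u_0$.

Since $\dim R$ is odd, the cover restricts to $\Mp(E)$. On this group consider
\[
 \cC(s)=\int_{[G]}\phi_{\g^{\hh}_{\ge2},\ff}(sg)\,\overline{\xi(g)}\,dg .
\]
All subspaces exchanged below are stable under $G$, so the exchanges commute with the integration against $\overline\xi$.

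\step1 {\it The Fourier coefficients of $\cC$.} Let $V_{1,i}$ and $V'_j$ be the weight spaces for $\hh+Z$. For $0<t\le1$ put
\[
 \mathfrak d_t=\mathfrak{sp}(V_1)_{\ge2}+\mathfrak{sp}(V')_{\ge2}+\ell\otimes W+\sum_{i+tj>1}V_{1,i}\otimes V'_j .
\]
Comparing weights, and using that $\ell$ is isotropic, one sees that $\mathfrak d_t$ is a subalgebra on which $\ff_c$ defines a character.

Start from the $c$-th Fourier coefficient of $\cC$ along $\exp F\ee'$. One application of Lemma \ref{lem:ex}, in weight one for $\hh+Z/2$, turns it into the coefficient for $(\mathfrak d_1,\ff_c)$. Now decrease $t$. At a jump, $\ff_c$ pairs $V_{1,i}\otimes V'_j$ perfectly with $V_{1,2-i}\otimes V'_{-j}$, where $i+tj=1$ and $j<0$. So Lemma \ref{lem:ex} applies again. Let $L_c(\phi)$ be the functional reached for small $t$.

In $B(\cD(x))$, unfold the sum over $V_2^-(F)$ in the first theta series. For the product of the two remaining theta series use Poisson summation:
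\[
 \theta_{\Phi_1}(1)\theta_{\Phi'}(1)=\sum_{w\in W(F)}(\overline\omega(w)\Phi_1,\Phi').
\]
The pairing is invariant under $\ell\otimes W$, for one of the two signs of the basis of $V_2$, which we choose. Hence
\begin{equation}\label{eq:BL}
 B(\cD(x))=\int_{(V_{1,1}\otimes(V_2^-\oplus W))(\A)}L_1(u\phi)\,\bigl((u\Phi)(0),\Phi'\bigr)\,du .
\end{equation}
The same holds for every $c$. By Proposition \ref{prop:first}(iii), the nonconstant Fourier coefficients of $\cC$ are supported on squares.

\step2 {\it The constant term of $\cC$.} We check the hypothesis of Lemma \ref{lem:def} for $\ff$ and $-Z$. Let $Y\in\mathcal Z\cap(\ff+\g^\ee)$, and let $H=E\otimes R_{2k}$ be the top weight space. Then $E\otimes R=\bigoplus_{j\le2k}Y^jH$. By \eqref{eq:small}, $Y^{2k}H$ is the whole image of $Y^{2k}$. So $Y$ preserves $E\otimes R$, and $Y^{2k+1}=Y^{2k}b$ on $H$ for a nilpotent $b\in\mathfrak{sl}(E)$.

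The element $Y'=\ff+b/(2k+1)$ satisfies the same relation. The map $Y^jv\mapsto Y'^jv$, for $v\in H$, conjugates $Y$ to $Y'$ on $E\otimes R$, and it is the identity modulo higher weights. The Slodowy slice is a cross-section for such conjugations. Thus $Y=Y'$ on $E\otimes R$, as required.

Consequently the constant term along $\exp F\ff'$ is
\begin{equation}\label{eq:Cm}
 \cC^-(s)=\int_{\exp(\g^{\hh}_{\ge2}\cap\g^Z_{>0})}\la\lambda(u_0^{-1}us\phi),\xi\ra\,du .
\end{equation}
It is not identically zero, by Lemma \ref{lem:lam}. Scale $E_-$ by $z$. The modulus character, the central character in (T2) and the Jacobian multiply $|\cC^-|$ by $|z|$ to the power
\[
 (2k+1)(k+1+n)-\Bigl(k+\frac{k+1}2\Bigr)-\bigl(2k(k+1)+2nk\bigr)=\frac12 .
\]

\step3 {\it The function $\cC$ is an even theta series.} By Step 2, $\cC$ is square-integrable, with constant term in a fixed principal series. So it lies in the discrete spectrum. By Step 1, every irreducible constituent has Fourier coefficients in one square class. Such representations are the constituents of the Weil representation \cite{Wa}. These have distinct central characters, and only the everywhere even one is not cuspidal.

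The element $-1\in\Sp(E)$ is the product of central elements of $\Sp(V)$ and $G$. So all the functions $\cC$ have the same central character. Since some $\cC^-$ is nonzero, we conclude that $\cC(s)=\sum_{y\in F}(s\Psi)(y)$, with $\Psi$ even at every place.

Normalize the coordinate so that the first Fourier coefficient is $2\Psi(1)$. The Jacquet integral of $\cC^-$ over $F_S$, defined by analytic continuation, is
\[
 \int_{F_S}\int_{F_S}\Psi(y)\psi(z(y^2-1))\,dy\,dz=2^{|S|}\Psi(1).
\]
So the first coefficient is $2^{1-|S|}$ times this Jacquet integral.

\step4 We have written $L_1$ as $2^{1-|S|}$ times a repeated integral of $\la\lambda(u_0^{-1}\,\cdot\,\phi),\xi\ra$ over $F_S$. This repeated integral makes sense, and is $(U',\psi_U)$-equivariant, on the whole induced representation in (T2).

The integral \eqref{eq:Cm}, the Jacquet integral and the first exchange together run over the $Z$-positive part of $\mathfrak d_1$, that is, over the $\exp\mathfrak d_1$-orbit of $u_0X$. After conjugation by $u_0$, this orbit is parametrized by
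\[
 \Sym^2V_1^+\ +\ \sum_{i\ge3}V_{1,i}\otimes W\ +\ \sum_{j<0,\ i+j\ge2}V_{1,i}\otimes V'_j .
\]
The later exchanges add the $V_{1,i}\otimes V'_j$ with $i\ge3$ and $i+j\le0$. Altogether we obtain coordinates on $(U'\cap P(X))\backslash U'$. The changes of variables are defined over $F$, so they preserve the measures.

By Fubini's theorem, the repeated integral agrees with $\Lambda$ on sections compactly supported in $\Omega$. By Lemma \ref{lem:reg} it agrees with $\Lambda$ everywhere. Insert this in \eqref{eq:BL} and substitute $u\to u_0u$.
\end{proof}

\section{The period on $\Sp_{2n}\times\Mp_{2n}$}\label{sec:P}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $L(\hf,\Pi\times\Sigma)=0$, then $\mathcal P=0$ by \cite[Theorem 1.1]{Ya}. We therefore assume that the central value is nonzero. Put
\[
 \beta^{\rm aut}(\eta',\eta)=\sum_vp(\eta',v)\,\overline{p(\eta,v)},
\]
where $v$ runs over an orthonormal basis of the vectors of $\pi$ that are spherical outside $S$. By uniqueness, $\beta^{\rm aut}$ and $\beta_{\pi_S}$ are linearly dependent. They are related by the same constant as $|\mathcal P|^2$ and $\alpha_S$. We may assume that they are not both zero.

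\step1 {\it Choice of a vector.} Take $\xi$ and $\Phi'$ to be $K$-finite, and let $\eta=\xi\otimes\overline{\Phi'}$. For $\pi'$ in the packet of $\Pi_S$, put
\[
 R_{\pi'}(x)=\int_{(V_1^+\otimes V_2^-)(F_S)}Z_{\pi'}\bigl(\hf;yf_\phi,(y\Phi)(0)\bigr)\,dy,
\]
with the Whittaker functional of $\Sigma$ applied to $yf_\phi$. Matrix coefficients of distinct $\pi'$ are independent, so Proposition \ref{prop:local} shows that each $Z_{\pi'}(\frac12)$ factors through $M$. Thus $R_{\pi'}(x)$ depends only on $x$. Define $R^{\rm aut}$ in the same way, with $\beta^{\rm aut}$ in \eqref{eq:Z}, continued to $\frac12$ by Proposition \ref{prop:RS}.

The integral over $y$ is the sequence of exchanges in Proposition \ref{prop:first}(i). So $R_{\pi'}$ factors through an equivariant map
\[
 T_S\otimes\overline\omega_{V'}\to\Sigma_S|\cdot|^{-1/2}\rtimes\pi',
\]
which is nonzero when $\beta_{\pi'}\ne0$. The same holds for $R^{\rm aut}$, with $\pi'=\pi_S$.

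Let $\rho$ be the residual representation ${\rm Res}\,\Eis(\Sigma|\cdot|^{1/2}\rtimes\pi)$. It is nonzero because $C_\Sigma\ne0$. Its component $\rho_S$ is the unique irreducible submodule of $\Sigma_S|\cdot|^{-1/2}\rtimes\pi_S$. It is not a constituent of $\Sigma_S|\cdot|^{-1/2}\rtimes\pi'$ for $\pi'\ne\pi_S$.

Choose $\eta$, and a $K$-finite $x$ mapping into $\rho_S$, such that $R_{\pi_S}(x)$ and $R^{\rm aut}(x)$ are not both zero. Apply to $x$ an element of the Hecke algebra of $\Sp(V')(F_S)$ which fixes its image in $\rho_S$. We choose this element to kill those other induced modules, and also the other members of the Arthur packet. Then $R_{\pi'}(x)=0$ for $\pi'\ne\pi_S$, and $\cD(x)$ is $\rho$-isotypic by Proposition \ref{prop:first}(ii).

Every local component of $\rho$ lies in the $L$-packet attached to the Arthur parameter. So $\rho$ has multiplicity one in the discrete spectrum \cite[Theorem 1.5.2 and the proof of Proposition 7.4.1]{Ar}. Hence $\cD(x)={\rm Res}\,\Eis(f')$ for some $f'\in\Sigma|\cdot|^{1/2}\rtimes\pi$.

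Let $\delta$ be the modulus character of $P(V_2^+)\subset\Sp(V')$. We evaluate in two ways the limit
\[
 B^\infty=\lim_{a\to0}\delta(a)^{-1/2}|\det a|^{1/2}B(a\cD(x)).
\]

\step2 {\it First evaluation.} Apply Proposition \ref{prop:second} to $ax$, and substitute $u\to aua^{-1}$. The Jacobian is $|\det a|^{-k-1}=(\delta/\delta_V)^{1/2}(a)$, and the Weil representation contributes $|\det a|^{1/2}$. The expression under the limit becomes
\[
 2^{1-|S|}\int\la\lambda_a(u\phi),\xi\ra\,\bigl((u\Phi)(ay_0),\Phi'\bigr)\,du .
\]
Apply Lemma \ref{lem:reg} to the family $(\lambda_a)$, viewed as one map into a Banach space of convergent sequences. This allows us to pass to the limit under the integral.

By the uniqueness in Lemma \ref{lem:reg}, the integral of $\lambda_0$ may be computed first over $N(V_1^+)\cap\Sp(V_1\oplus W)$ and then over $V_1^+\otimes V_2^-$. The inner integral is $A_{-1/2}$. Lemma \ref{lem:lam} and Proposition \ref{prop:local} now give
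\begin{equation}\label{eq:one}
 B^\infty=\frac{2\,\kappa_{\pi_S}\,C_\Pi}{L^S(\hf,\Pi\times\Sigma)}\,R_{\pi_S}(x).
\end{equation}

\step3 {\it Second evaluation.} By Proposition \ref{prop:RS}, $B(a\cD(x))=D_\Sigma J(\frac12;af')$. Let $\varphi_x\in\pi$ be the Whittaker coefficient, on $\GL(V_2^+)$, of the constant term of $\cD(x)$ along $P(V_2^+)$. It equals $C_\Sigma\int f'^{\,\rm Wh}(u)\,du$. So Lemma \ref{lem:asy} gives
\[
 B^\infty=\frac{D_\Sigma}{C_\Sigma}\,\mathcal P(\varphi_x,\Phi',\xi)
 =\frac{D_\Sigma}{C_\Sigma}\sum_v\la\varphi_x,v\ra\,\overline{p(\eta,v)} .
\]
Compute $\la\varphi_x,v\ra$ by Proposition \ref{prop:first}(i), (T3) and Proposition \ref{prop:RS}. The result is
\begin{equation}\label{eq:two}
 B^\infty=\frac{D_\Sigma D_\Pi}{C_\Sigma}\,R^{\rm aut}(x).
\end{equation}

\step4 Comparing \eqref{eq:one} with \eqref{eq:two} and using \eqref{eq:CD}, we obtain
\[
 \beta^{\rm aut}=\kappa_{\pi_S}\,2^{1-r_\Pi-r_\Sigma}\,
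 \frac{L^S(\hf,\Pi\times\Sigma)}{L^S(1,\Pi,\wedge^2)\,L^S(1,\Sigma,\Sym^2)}\;\beta_{\pi_S}.
\]
In particular both forms are nonzero, and both are positive semidefinite. The values at $1$ are positive, and the central value is nonnegative by Lapid's theorem \cite{La}. Since $|\kappa_{\pi_S}|=1$, it follows that $\kappa_{\pi_S}=1$.
\end{proof}

\section*{Statement of AI use}
This paper was written by an AI system. Its arguments have not been checked by a human referee.

\end{document}
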